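\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\dist}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dive}{div}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
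\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}

\title{From penalised to manifold-valued SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a closed string in $\R^d$, driven by space-time white noise and attracted to a compact submanifold $M$ by a potential of strength $\kappa^2$. We show that, at equilibrium, it converges as $\kappa\to+\infty$ to the $M$-valued stochastic heat equation defined by the $L^2$ Dirichlet form on the loop space of $M$. No counterterm is needed, but a potential depending on the curvature of the embedding appears in the limit. In particular, the Langevin dynamics of the one-dimensional linear $O(d)$ model converges to that of the nonlinear sigma model.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
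\tableofcontents

\section{Introduction}

\subsection{The penalised and the constrained Brownian motion}
Let $M\subset\R^d$ be a smooth compact connected submanifold without boundary, of codimension $k\in\{1,\dots,d-1\}$. We write $\dist(r)$ for the distance from $r$ to $M$ and, for $r$ close to $M$, $\pi(r)$ for the nearest point of $M$. Let $P(y)$ be the orthogonal projection onto $T_yM$, and let $H$ be the trace of the second fundamental form. Brownian motion on $M$ solves
\begin{equation}\label{eq:Y}
\dd Y_s=P(Y_s)\,\dd B_s+\tfrac12H(Y_s)\,\dd s\,,
\end{equation}
where $B$ is a Brownian motion in $\R^d$. This process arises when $B$ is pushed towards $M$ by a large drift \cite{Kat,FN}. If $B$ is instead conditioned to stay close to $M$, the limit is \eqref{eq:Y} weighted by the potential $\frac14\mathrm{Scal}-\frac18|H|^2$, see \cite{SSWW}. The same potential appears for Schr\"odinger operators with a steep well along $M$ \cite{JK,FH}.

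\subsection{A penalised SPDE}
The counterpart of these procedures for a string is the equation
\begin{equation}\label{eq:SPDE}
\partial_tu_t(x)=\frac12\partial^2_{xx}u_t(x)-\frac12\nabla(\kappa^2U+U_0)(u_t(x))+\dot W_t(x)\,,\qquad x\in\T=\R/\mathbb Z\,,
\end{equation}
where $\dot W$ is an $\R^d$-valued space-time white noise, $U\ge0$ vanishes exactly on $M$, and $U_0$ is bounded. Such random strings go back to \cite{Fun83}. Without noise, letting $\kappa\to+\infty$ is a classical way to construct the harmonic map flow \cite{CS}. With noise, one expects a limit of the form
\begin{equation}\label{eq:formal}
\partial_tu=\frac12\nabla_{\partial_xu}\partial_xu+h(u)+P(u)\dot W\,,\qquad u_t(x)\in M\,,
\end{equation}
for some vector field $h$. This equation was solved in \cite{Fun92} for a spatially regular noise. For white noise it is singular. Local solutions were obtained with regularity structures in \cite{Hai,BGHZ}, and global reversible dynamics were constructed with Dirichlet forms in \cite{RWZZ,CWZZ}.

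All these constructions start from an equation or a measure that already lives on $M$. To our knowledge, the convergence of \eqref{eq:SPDE} with white noise was open, even when $M$ is a sphere. The closest work is \cite{RWZZ}. It treats an approximation by piecewise geodesic strings at a heuristic level, and points to a uniqueness property of the limiting Dirichlet form as the obstacle to a proof.

We work under the following assumption.

\begin{assumption}\label{ass}
The function $U_0$ belongs to $C_b^\infty(\R^d)$. The function $U$ is smooth, its derivatives grow at most polynomially, its Hessian is bounded from below, and $U\ge c\,\dist^2$ for some $c>0$. On a tubular neighbourhood $O$ of $M$ there are smooth maps $S:O\to\R$, $\theta:O\to(0,\infty)$ and $n:O\to\R^d$ such that
\[
S=\tfrac12\dist^2+O(\dist^3)\,,\qquad n(r)=r-\pi(r)+O(\dist^2)\,,\qquad\theta=1\text{ on }M\,,
\]
and
\begin{equation}\label{eq:WKB}
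|\nabla S|^2=2U\,,\quad D\pi\,\nabla S=0\,,\quad Dn\,\nabla S=n\,,\quad\Delta S+2\nabla S\cdot\nabla\log\theta=k\,.
\end{equation}
We set $\Lambda:=U_0-\Delta\theta/(2\theta)$.
\end{assumption}

The local part of the assumption holds for the two usual penalisations.

\begin{example}\label{ex}
(a) Let $M$ be arbitrary and $U=\frac12\dist^2$ near $M$. Take $S=U$, $n=r-\pi(r)$ and $\theta=\det(I-A)^{-1/2}$, where $A$ is the shape operator at $\pi(r)$ in the direction $n(r)$. Then $\nabla S=n$ and $D\pi=(I-A)^{-1}P$, so that
\[
\Delta S=k-\Tr\big(A(I-A)^{-1}\big)=k-2\nabla S\cdot\nabla\log\theta\,.
\]
From $\log\theta=\frac12\Tr A+\frac14\Tr A^2+O(\dist^3)$ we get $\Delta\theta=\frac12|\mathrm{II}|^2-\frac14|H|^2$ on $M$, where $\mathrm{II}$ is the second fundamental form. By the Gauss equation,
\[
\Lambda=U_0+\tfrac14\mathrm{Scal}-\tfrac18|H|^2\quad\text{on }M\,.
\]

(b) Let $M$ be the unit sphere, $U=\frac18(|r|^2-1)^2$ and $U_0=0$. Take
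\[
S=\frac{(|r|-1)^2(|r|+2)}6\,,\qquad n=2\,\frac{|r|-1}{|r|+1}\,\frac r{|r|}\,,\qquad\theta=\frac{2|r|^{-(d-1)/2}}{1+|r|}\,.
\]
Here $\Lambda$ is constant on $M$.
\end{example}

\subsection{Main results}
Let $\cC=C(\T,\R^d)$ and $\cH=L^2(\T,\R^d)$. Equation \eqref{eq:SPDE} is reversible with respect to the probability measure
\[
\Q^\kappa(\dd w)\propto\exp\Big(-\int_\T(\kappa^2U+U_0)(w_x)\,\dd x\Big)\int_{\R^d}\mathbb W_{r,r}(\dd w)\,\dd r\,,
\]
where $\mathbb W_{r,r}$ is the law of the Brownian bridge from $r$ to $r$. Let $p_t$ be the transition density of \eqref{eq:Y}, let $\mathbb W^M_{y,y}$ be the law of its bridge, and define the probability measure
\[
\Q(\dd w)\propto\exp\Big(-\int_\T\Lambda(w_x)\,\dd x\Big)\int_Mp_1(y,y)\,\mathbb W^M_{y,y}(\dd w)\,\dd y\,.
\]
We begin with the static limit, which is the version for loops of the results recalled after \eqref{eq:Y}.

\begin{theorem}\label{thm:static}
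Under Assumption~\ref{ass}, $\Q^\kappa$ converges weakly to $\Q$ on $\cC$ as $\kappa\to+\infty$.
\end{theorem}

Let $\cF$ be the set of functions $F(w)=f(\langle w,\phi_1\rangle,\dots,\langle w,\phi_j\rangle)$ with $f\in C^1_b$ and $\phi_i\in\cH$ smooth. We write $\nabla F$ for the gradient in $\cH$ and, for a loop $w$ in $M$, $\nabla^MF(w)_x=P(w_x)\nabla F(w)_x$. The form
\begin{equation}\label{eq:E}
\cE(F,G)=\frac12\,\Q\big[\langle\nabla^MF,\nabla^MG\rangle\big]\,,\qquad F,G\in\cF\,,
\end{equation}
is closable in $L^2(\Q)$, see Section~\ref{sec:limit}. Its closure is the $L^2$ Dirichlet form of \cite{RWZZ} for the measure $\Q$. As in that paper, we call the associated process the $M$-valued stochastic heat equation. Our main theorem states that it is the limit of \eqref{eq:SPDE}.

\begin{theorem}\label{thm:dyn}
Under Assumption~\ref{ass}, let $u^\kappa$ be the solution of \eqref{eq:SPDE} whose initial condition has law $\Q^\kappa$ and is independent of the noise. Then
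\[
u^\kappa\underset{\kappa\to+\infty}{\Longrightarrow}u
\]
in $C([0,\infty)\times\T,\R^d)$, for the topology of locally uniform convergence. The limit $u$ is the stationary Markov process with marginal $\Q$ associated with the closure of \eqref{eq:E}.
\end{theorem}

By Example~\ref{ex}(b), the stationary solution of the $O(d)$ Ginzburg--Landau equation
\[
\partial_tu=\frac12\partial^2_{xx}u-\frac{\kappa^2}4(|u|^2-1)u+\dot W
\]
converges to the sphere-valued heat equation reversible for the Brownian loop measure. In Example~\ref{ex}(a), one can choose $U_0$ so that $\Lambda=0$ on $M$. By the Nash embedding theorem, the process of \cite{RWZZ} for the Brownian loop measure of any closed connected Riemannian manifold is thus a limit of classical SPDEs with additive noise.

\subsection{Reflection versus manifold constraint}
Our starting point is the work of Labb\'e, Le Guerch and Zambotti \cite{LLZ}, where a scalar string is forced onto a half-line. In that setting the penalising force is a nonnegative measure carried by the zero set. These two properties survive in the limit, and identify it as the reflected equation.

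There is no such sign for a manifold constraint. Heuristically, $u^\kappa$ lies at distance $\kappa^{-1/2}$ from $M$, so the force is of order $\kappa^{3/2}$ and oscillates rapidly. It has to produce the ill-defined quadratic term of \eqref{eq:formal}. Moreover $\Q^\kappa$ is not log-concave, so the stability theory of \cite{ASZ} is unavailable. One must also rule out that the fast normal modes slow down the tangential motion by a finite factor. Theorem~\ref{thm:dyn} shows that their only effect is the potential $\Lambda$.

\subsection{Proof strategy}
We take two ideas from \cite{LLZ}. The first is to write the penalised measure as the bridge of an explicit diffusion, and to pass to the limit through its transition densities. The second is to obtain tightness at equilibrium from the Lyons--Zheng decomposition \cite{LZ}. The Riccati equation behind the diffusion of \cite{LLZ} is replaced here by \eqref{eq:WKB}.

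We then use the diffusion for a new purpose. Its projection on $M$ solves an equation whose coefficients do not involve $\kappa$, and in the linearised equation $\kappa$ only damps the normal component. This yields integration by parts formulae for $\Q^\kappa$ whose terms are bounded uniformly in $\kappa$. To make these terms converge to functions of the limiting loop, we rotate the driving noise. This device is due to Bismut and Driver \cite{Bis,Dri}, and its effect is close to the filtering of redundant noise in \cite{EY}.

It follows that limit points of the resolvents have a gradient in a weak sense. The role of weak gradients in the convergence of Dirichlet forms is well known \cite{Kol}. To conclude, we show that a bounded function with a weak gradient lies in the domain of $\cE$. We condition on the values of the loop on a grid, as in \cite{Ebe}, and differentiate the conditional expectation as in the two-scale method of \cite{GOVW}. We then iterate over dyadic scales and average over the translations of the grid.

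\subsection{Possible extensions}
Theorem~\ref{thm:dyn} is an equilibrium statement, and we do not treat deterministic initial conditions. It is conjectured in \cite{RWZZ} that the process defined by the Dirichlet form agrees with a solution given by regularity structures. We neither use nor prove this. It would also be natural to allow potentials whose normal Hessian varies along $M$, for which the energy $k\kappa/2$ subtracted in \eqref{eq:Lk} below would no longer be constant.

\subsection{Outline of the paper}
Section~\ref{sec:static} introduces the diffusion and proves Theorem~\ref{thm:static}. Section~\ref{sec:forms} contains the integration by parts formulae and the study of weak gradients. Theorem~\ref{thm:dyn} is proved in Section~\ref{sec:dyn}. Throughout, $\kappa$ is large and the constants $c,C>0$ do not depend on it.

\section{Convergence of the stationary measures}\label{sec:static}

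\subsection{Key propositions and proof of Theorem~\ref{thm:static}}
On $M$ we have $D\pi=P$ and $Dn=I-P$. After shrinking $O$, we can therefore fix $\rho>0$ such that the sets $O_j=\{S<j\rho\}$, $j=1,2,3$, are smooth relatively compact neighbourhoods of $M$ in $O$, and such that on $O_3$
\begin{equation}\label{eq:tube}
S\asymp U\asymp\dist^2\,,\qquad|z|\le C\big(|D\pi\,z|+|Dn\,z|\big)\quad\text{for all }z\in\R^d\,.
\end{equation}
Let $g:\R\to\R$ be smooth, with $0\le g'\le1$, $g(s)=s$ for $s\le2\rho$, and $g$ constant on $[3\rho,\infty)$. Extend $g(S)$ by this constant outside $O_3$. Extend $\theta$ from $O_3$ to a smooth positive function which is constant outside a compact set. Put
\begin{equation}\label{eq:Lk}
\psi=\theta e^{-\kappa g(S)}\,,\quad b=\nabla\log\psi\,,\quad m(\dd r)=\psi^2\,\dd r\,,\quad\Lambda_\kappa=\kappa^2U+U_0-\frac{k\kappa}2-\frac{\Delta\psi}{2\psi}\,.
\end{equation}
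The drift $b$ is smooth and compactly supported, and $|b|+|Db|\le C\kappa$. We consider the diffusion
\begin{equation}\label{eq:X}
\dd X_s=b(X_s)\,\dd s+\dd B_s\,,\qquad X_0=r\,,
\end{equation}
with generator $L$ and expectation $\E_r$, and the weighted expectation
\[
\bE_{r,s}[\Phi]=\E_r\Big[\Phi\,\exp\Big(-\int_0^s\Lambda_\kappa(X_{s'})\,\dd s'\Big)\Big]\,.
\]

\begin{proposition}\label{prop:doob}
We have $\Lambda_\kappa=\Lambda$ on $O_2$ and $\Lambda_\kappa\ge-C$ on $\R^d$. There are smooth, positive and symmetric kernels $q_t$ such that $\bE_{r,t}[f(X_t)]=\int q_t(r,r')f(r')\,m(\dd r')$. Set $\cZ_{\kappa,t}=\int q_t(r,r)\,m(\dd r)$. For every functional $\Phi\ge0$ of $(w_{s'})_{s'\le s}$, with $s<1$,
\begin{equation}\label{eq:one}
\cZ_{\kappa,1}\,\Q^\kappa[\Phi]=\int m(\dd r)\,\bE_{r,s}\big[\Phi(X)\,q_{1-s}(X_s,r)\big]\,.
\end{equation}
For every $c\in\T$ and every functional $\Phi\ge0$ of $(w_{c+s},w_{c-s})_{s\le\ell}$, with $\ell<1/2$,
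\begin{equation}\label{eq:two}
\cZ_{\kappa,1}\,\Q^\kappa[\Phi]=\int m(\dd r)\,(\bE_{r,\ell}\otimes\bE_{r,\ell})\big[\Phi(X^+,X^-)\,q_{1-2\ell}(X^+_\ell,X^-_\ell)\big]\,.
\end{equation}
\end{proposition}

The same formulae hold for $\Q$, with $X$, $\Lambda_\kappa$ and $m$ replaced by $Y$, $\Lambda$ and the volume of $M$. We write $\bE^M_{y,s}$, $q^M_t$ and $\cZ$ for the corresponding objects. In particular, on an arc of length at most $1/2$, $\Q$ has a bounded density with respect to the stationary Brownian motion on $M$.

We next linearise \eqref{eq:X}. Let $\bar P=P\circ\pi$ and, for $r\in O_3$ and $z\in\R^d$,
\[
\Omega(r,z)=(I-2\bar P(r))\,\partial_z\bar P(r)\,.
\]
Differentiating $(I-2\bar P)^2=I$ shows that this matrix is antisymmetric. Let $r\in O_1$, let $|z|\le1$, and let $\tau$ be the exit time of $X$ from $O_2$. Let $Z$ solve
\begin{equation}\label{eq:Z}
\dd Z_s=Db(X_s)Z_s\,\dd s+\Omega(X_s,Z_s)\,\dd B_s\,,\qquad Z_0=z\,,
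\end{equation}
up to time $\tau$, and keep $Z$ constant afterwards. For $\ell\in(0,1]$ and $s\le\ell$, set $\chi_s=1-s/\ell$ and
\begin{equation}\label{eq:J}
\begin{gathered}
J^\kappa_s=\chi_sZ_s\,,\qquad h_s=-\ell^{-1}Z_s-\mathbf 1_{\{s>\tau\}}Db(X_s)J^\kappa_s\,,\\
\sigma^\kappa=\int_0^\ell h_s\cdot\dd B_s+\int_0^\ell\nabla\Lambda_\kappa(X_s)\cdot J^\kappa_s\,\dd s\,.
\end{gathered}
\end{equation}
These are functionals of $X$, because $B$ is one. Their analogues on $M$ are built from the solution of
\begin{equation}\label{eq:v}
\dd v_s=(\partial_{v_s}P)(Y_s)\,P(Y_s)\,\dd B_s+\tfrac12\partial_{v_s}H(Y_s)\,\dd s\,,\qquad v_0=z\in T_{Y_0}M\,,
\end{equation}
which is the damped parallel transport along $Y$. Namely,
\begin{equation}\label{eq:Jlim}
J_s=\chi_sv_s\,,\qquad\sigma=-\frac1\ell\int_0^\ell v_s\cdot\dd Y_s+\int_0^\ell\nabla\Lambda(Y_s)\cdot J_s\,\dd s\,.
\end{equation}
Since $P(Y)\,\dd B=P(Y)\,\dd Y$, the process $v$ and the pair $(J,\sigma)$ are functionals of $Y$ alone.

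\begin{proposition}\label{prop:diff}
Fix $\ell\in(0,1]$.
\begin{enumerate}
\item For every $p\ge1$, the $p$-th moments of $\sup_s|J^\kappa_s|$ and $\sigma^\kappa$ are bounded uniformly in $\kappa$, $r\in O_1$ and $|z|\le1$.
\item If $r\to y\in M$ and $z\to z'\in T_yM$ as $\kappa\to+\infty$, then $(X,J^\kappa,\sigma^\kappa)\to(Y,J,\sigma)$ in probability in $C([0,1],\R^d)\times L^2((0,\ell),\R^d)\times\R$, where $(Y,v)$ starts from $(y,z')$. Moreover $v_s\in T_{Y_s}M$ and $|v_s|\le C$ for all $s\le1$, almost surely.
\item If $\Psi$ is a bounded $C^1$ functional on $C([0,\ell],\R^d)$ with bounded derivative, then for $r\in O_1$
\begin{equation}\label{eq:bismut}
z\cdot\nabla_r\,\bE_{r,\ell}[\Psi(X)]=\bE_{r,\ell}\big[D\Psi(X)J^\kappa-\Psi(X)\sigma^\kappa\big]\,.
\end{equation}
\end{enumerate}
\end{proposition}

Two further propositions control the loop measures and the kernels.

\begin{proposition}\label{prop:mom}
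For $p\ge1$ and $x,x'\in\T$ we have $\Q^\kappa[|w_x-w_{x'}|^p]\le C_p|x-x'|^{p/2}$. For $t\in\{1/2,1\}$,
\begin{equation}\label{eq:conc}
\frac1{\cZ_{\kappa,t}}\int U(r)\,q_t(r,r)\,m(\dd r)\le\frac C\kappa\,.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:ker}
For every $t\in(0,1]$,
\begin{equation}\label{eq:ker}
\int\|q_t(\cdot,r')\|_{C^{1/2}(O_1)}\,m(\dd r')\le C_t\,.
\end{equation}
Moreover $\cZ_{\kappa,1}\le C$. If $\Phi\ge0$ is a functional of $(w_s)_{s\le1/2}$ which vanishes unless $w_0\in O_1$, then
\begin{equation}\label{eq:dom}
\cZ_{\kappa,1}\,\Q^\kappa[\Phi]\le C\sup_{r\in O_1}\E_r[\Phi^2]^{1/2}\,.
\end{equation}
\end{proposition}

We shall prove a stronger form of Theorem~\ref{thm:static}. Fix a smooth $\eta:\R^d\to[0,1]$, compactly supported in $O_1$ and equal to $1$ near $M$. For a unit vector $e\in\R^d$, set $\xi(r)=\eta(r)\bar P(r)e$. Given $\ell\le1/4$, we view $(J^\kappa,\sigma^\kappa)$ and $(J,\sigma)$ as functions of a loop $w$, by evaluating them on $(w_s)_{s\le\ell}$ with $z=\xi(w_0)$. They are set to zero if $w_0\notin O_1$.

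\begin{proposition}\label{prop:joint}
The law of $(w,J^\kappa,\sigma^\kappa)$ under $\Q^\kappa$ converges to that of $(w,J,\sigma)$ under $\Q$. All moments of $\sup_s|J^\kappa_s|$ and $\sigma^\kappa$ under $\Q^\kappa$ are bounded uniformly in $\kappa$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:joint} and Theorem~\ref{thm:static}]
Fix $s\in[1/2,1)$, set $t=1-s$, and let $\Phi$ be a bounded continuous function of $(w|_{[0,s]},J^\kappa,\sigma^\kappa)$. Given $\eps>0$, choose finitely many points $y_j\in M$ and continuous functions $\varphi_j\ge0$, supported in $O_1\cap B(y_j,\eps)$, whose sum is at most $1$ and equals $1$ near $M$. By \eqref{eq:conc}, the bound $\cZ_{\kappa,1}\le C$ and \eqref{eq:one},
\[
\cZ_{\kappa,1}\Q^\kappa[\Phi]=\sum_j\int m(\dd r)\,\bE_{r,s}\big[\Phi\,\varphi_j(X_s)\,q_t(X_s,r)\big]+o(1)
\]
as $\kappa\to+\infty$. By \eqref{eq:ker}, replacing $q_t(X_s,r)$ with $q_t(y_j,r)$ changes the sum by at most $C\eps^{1/2}$. The new sum equals
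\[
\sum_j\bE_{y_j,t}\big[f_j^\kappa(X_t)\big]\,,\qquad\text{where }f_j^\kappa(r)=\bE_{r,s}[\Phi\,\varphi_j(X_s)]\,.
\]
The functions $f_j^\kappa$ are uniformly bounded. By Proposition~\ref{prop:doob} and Proposition~\ref{prop:diff}(2), $f_j^\kappa(r)$ tends to $\bE^M_{y,s}[\Phi\,\varphi_j(Y_s)]$ whenever $r\to y\in M$ as $\kappa\to+\infty$. We apply Proposition~\ref{prop:diff}(2) again, now from $y_j$, and find that the sum converges to
\[
\sum_j\int_Mq^M_t(y_j,y)\,\bE^M_{y,s}[\Phi\,\varphi_j(Y_s)]\,\dd y\,.
\]
Since $q_t^M$ is smooth, this is $\cZ\,\Q[\Phi]+O(\eps)$. Hence $\cZ_{\kappa,1}\Q^\kappa[\Phi]\to\cZ\,\Q[\Phi]$. The case $\Phi=1$ gives $\cZ_{\kappa,1}\to\cZ>0$, and therefore $\Q^\kappa[\Phi]\to\Q[\Phi]$.

The family $(\Q^\kappa)$ is tight by Proposition~\ref{prop:mom} and Kolmogorov's criterion. As $s<1$ is arbitrary, the convergence in law follows. The moment bounds follow from \eqref{eq:dom} and Proposition~\ref{prop:diff}(1).
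\end{proof}

It remains to prove Propositions~\ref{prop:doob}--\ref{prop:ker}.

\subsection{Estimates on the diffusion}

\begin{proof}[Proof of Proposition~\ref{prop:doob}]
Write $g',g''$ for $g'(S),g''(S)$, extended by zero outside $O_3$. By \eqref{eq:WKB},
\[
\Lambda_\kappa=\kappa^2U(1-g'^2)-\frac{k\kappa}2(1-g')+\kappa Ug''+U_0-\frac{\Delta\theta}{2\theta}\,.
\]
On $O_2$ the first three terms vanish. Outside $O_2$ we have $U\ge c$. The function $a=1-g'$ is nonnegative with a bounded second derivative, so $|g''|\le C\sqrt a$. The first three terms are thus bounded below by $c\kappa^2a-C\kappa\sqrt a\ge-C$.

By Girsanov's theorem and It\^o's formula for $\log\psi$, the law of $X$ on $[0,t]$ has density
\[
\frac{\psi(w_t)}{\psi(r)}\exp\Big(-\int_0^t\frac{\Delta\psi}{2\psi}(w_s)\,\dd s\Big)
\]
with respect to Brownian motion started at $r$. Define $q_t$ by letting $\psi(r)q_t(r,r')\psi(r')$ be the Feynman--Kac kernel of the potential $\kappa^2U+U_0-k\kappa/2$. This kernel is smooth, positive and symmetric. The stated identities now follow from the Markov property and the reversibility of Brownian motion.
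\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:diff}]
\emph{Confinement.} On $O_2$, \eqref{eq:WKB} and \eqref{eq:tube} give
\[
Le^{\kappa S}=\kappa e^{\kappa S}\big(\tfrac k2-\kappa U\big)\le C\kappa\,.
\]
By optional stopping, for $S(r)<\beta\le2\rho$,
\begin{equation}\label{eq:exit}
\mathbb P_r\big(X\text{ leaves }\{S<\beta\}\text{ by time }1\big)\le e^{-\kappa\beta}\big(e^{\kappa S(r)}+C\kappa\big)\,.
\end{equation}
In particular $\mathbb P_r(\tau\le1)\le C\kappa e^{-\kappa\rho}$ for $r\in O_1$.

\emph{Moments.} For a smooth map $\phi$ and $s\le\tau$, It\^o's formula gives
\begin{equation}\label{eq:ito}
\dd\big(D\phi(X)Z\big)=D(L\phi)(X)Z\,\dd s+\big[D^2\phi(X)(Z,\cdot)+D\phi(X)\Omega(X,Z)\big]\dd B\,.
\end{equation}
Indeed, the cross variation is the contraction of the symmetric tensor $D^2\phi$ with the antisymmetric matrix $\Omega$, and hence vanishes. By \eqref{eq:WKB}, the maps $L\pi$ and $Ln+\kappa n$ are smooth and independent of $\kappa$ on $O_2$. Thus $v^\kappa=D\pi(X)Z$ and $\omega=Dn(X)Z$ satisfy, up to time $\tau$,
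\[
\dd v^\kappa=O(|Z|)\,\dd s+O(|Z|)\,\dd B\,,\qquad\dd\omega=-\kappa\omega\,\dd s+O(|Z|)\,\dd s+O(|Z|)\,\dd B\,,
\]
and $|Z|\le C(|v^\kappa|+|\omega|)$ by \eqref{eq:tube}. In It\^o's formula for $(|v^\kappa|^2+|\omega|^2)^p$, the term containing $\kappa$ is nonpositive. The Burkholder--Davis--Gundy and Gronwall inequalities then give the first bound in
\begin{equation}\label{eq:Zb}
\E_r\Big[\sup_{s\le1}|Z_s|^{2p}\Big]\le C_p\,,\qquad\kappa\,\E_r\int_0^{1\wedge\tau}|\omega_s|^2\,\dd s\le C\,,
\end{equation}
and the second follows from It\^o's formula for $|\omega|^2$.

We have $|\nabla\Lambda_\kappa(r)|\le C\kappa^2(1+|r|)^C$ and $|X_s-r|\le C\kappa+|B_s|$. The integrands in \eqref{eq:J} are therefore bounded by
\[
C|Z_s|\Big(1+\mathbf 1_{\{\tau\le1\}}\kappa^C\big(1+\sup_{s'\le1}|B_{s'}|\big)^C\Big)\,.
\]
Since $\mathbb P_r(\tau\le1)$ is exponentially small, (1) follows.

\emph{Convergence.} Let $r\to y\in M$. By \eqref{eq:exit}, $\mathbb P_r(\tau\le1)\to0$ and $\sup_{s\le1}\dist(X_s)\to0$ in probability. Since $Dn=I-D\pi+O(\dist)$, we have $|Z-v^\kappa|\le|\omega|+C\dist(X)|Z|$. By \eqref{eq:Zb}, $Z-v^\kappa\to0$ in $L^2(0,1\wedge\tau)$, in probability.

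We now evaluate the coefficients of $(\pi(X),v^\kappa)$ at a point of $M$ and a tangent vector $v$. There $D\pi=P$ and $D^2\pi(v,\cdot)=\partial_vP$. As $\pi$ is constant along normal lines, $\Delta\pi=H$. As $\theta=1$ on $M$, $P\nabla\theta=0$, and so $L\pi=\frac12H$ on $M$. Finally,
\[
D^2\pi(v,\cdot)+D\pi\,\Omega=\partial_vP-P\,\partial_vP=(\partial_vP)P\,.
\]
By \eqref{eq:ito}, $(\pi(X),v^\kappa)$ solves the system \eqref{eq:Y}, \eqref{eq:v} up to time $\tau$, with errors in the drift and diffusion coefficients bounded by
\[
C\big(\dist(X)(1+|Z|)+|Z-v^\kappa|\big)\,.
\]
These errors vanish in $L^2(0,1\wedge\tau)$, in probability. Extended smoothly to the ambient space, the system is locally Lipschitz, and it does not explode since \eqref{eq:v} is linear. By localisation and Gronwall's lemma, $(\pi(X),v^\kappa)\to(Y,v)$ uniformly on $[0,1]$, in probability.

Hence $v$ is tangent, $X\to Y$ uniformly and $Z\to v$ in $L^2(0,1)$. Since $H$ is normal, $v\cdot\dd B=v\cdot\dd Y$, and the convergence of $(J^\kappa,\sigma^\kappa)$ follows. The matrix $(\partial_vP)P=(I-P)\partial_vP$ takes values in the normal space. So $|v|^2$ has no martingale part and $\dd|v|^2=O(|v|^2)\,\dd s$. This proves (2).

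\emph{The derivative formula.} Let $\Omega_s$ be an antisymmetric matrix process and $h_s$ a vector process, both bounded and adapted. By L\'evy's characterisation and Girsanov's theorem, $B^\eps=\int e^{\eps\Omega}\,\dd B+\eps\int h\,\dd s$ is a Brownian motion under the measure with density
\[
\exp\Big(-\eps\int_0^\ell h\cdot e^{\eps\Omega}\,\dd B-\frac{\eps^2}2\int_0^\ell|h|^2\,\dd s\Big)\,.
\]
Solve \eqref{eq:X} from $r+\eps z$ with noise $B^\eps$, and differentiate at $\eps=0$. For a $C^1$ functional $G$ such that $G$ and $DG$ grow at most polynomially, we obtain
\[
z\cdot\nabla_r\E_r[G(X)]=\E_r\Big[DG(X)K-G(X)\int_0^\ell h\cdot\dd B\Big]\,,
\]
where $K_0=z$ and $\dd K=Db(X)K\,\dd s+\Omega\,\dd B+h\,\dd s$. By truncation, this extends to $\Omega$ and $h$ whose suprema have moments of all orders. For $\Omega_s=\mathbf 1_{\{s\le\tau\}}\chi_s\Omega(X_s,Z_s)$ and $h$ as in \eqref{eq:J}, we have $K=J^\kappa$. Taking $G=\Psi\exp(-\int_0^\ell\Lambda_\kappa)$ gives \eqref{eq:bismut}.
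\end{proof}

\subsection{Moment bounds and estimates on the densities}

\begin{proof}[Proof of Proposition~\ref{prop:mom}]
The first bound is the Gaussian domination of \cite{FSS}, whose proof we recall. Let $\mathsf G$ be the heat semigroup of $\R^d$ at time $1/(2N)$, and set $\mathsf A=\mathsf Ge^{-(\kappa^2U+U_0)/N}\mathsf G$. This operator is positive and trace class. Replace the integral in the definition of $\Q^\kappa$ by a Riemann sum of mesh $1/N$. The partition function is then $\Tr\mathsf A^N$.

Let $a\in\R^d$ and $s=j/N$. Completing the square in $j$ Gaussian kernels shows that the integral of $e^{a\cdot(w_s-w_0)}$ equals
\[
e^{s|a|^2/2}\,\Tr\big((\mathsf A\mathsf t)^j\mathsf A^{N-j}\big)\,,
\]
where $\mathsf t$ is a translation, hence unitary. By H\"older's inequality for Schatten norms, this trace is at most $\Tr\mathsf A^N$. Let $N\to\infty$ along powers of $2$, using dominated convergence for the partition function and Fatou's lemma for the integral. We get
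\[
\Q^\kappa\big[e^{a\cdot(w_s-w_0)}\big]\le e^{s|a|^2/2}
\]
for dyadic $s$, and then for all $s\in[0,1]$. Rotation invariance gives the moment bound.

For \eqref{eq:conc}, let $\mathcal N(\lambda)$ be the trace of the Feynman--Kac semigroup of $\lambda U+U_0$ at time $t$. It is finite and nonincreasing in $\lambda>0$. On a ball of radius $\kappa^{-1/2}$ centred on $M$ we have $\kappa^2U\le C\kappa$, and the first Dirichlet eigenvalue of this ball is $C\kappa$. Hence $\mathcal N(\kappa^2)\ge e^{-C\kappa}$. Let $I$ be the left-hand side of \eqref{eq:conc}. By Jensen's inequality and rotation invariance,
\[
e^{\kappa^2tI/2}\le\frac{\mathcal N(\kappa^2/2)}{\mathcal N(\kappa^2)}\le\mathcal N(1)\,e^{C\kappa}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ker}]
Apply \eqref{eq:bismut} with $\ell=t$ and $\Psi=f(X_t)$, for $f\in C_c^\infty(\R^d)$. Since $J^\kappa_t=0$,
\[
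\int z\cdot\nabla_rq_t(r,r')\,f(r')\,m(\dd r')=-\bE_{r,t}[f(X_t)\sigma^\kappa]\,.
\]
Set $p=2d$. By H\"older's inequality, Proposition~\ref{prop:diff}(1) and duality,
\[
\sup_{r\in O_1}\int\big(1+|\nabla_r\log q_t(r,r')|^p\big)\,q_t(r,r')\,m(\dd r')\le C_t\,.
\]
Integrating in $r\in O_1$ with respect to Lebesgue measure gives
\[
\int\|q_t(\cdot,r')^{1/p}\|^p_{W^{1,p}(O_1)}\,m(\dd r')\le C_t\,.
\]
Morrey's embedding $W^{1,2d}(O_1)\subset C^{1/2}(O_1)$ and the inequality $\|\phi^p\|_{C^{1/2}}\le C\|\phi\|^p_{C^{1/2}}$ now yield \eqref{eq:ker}. For $t\in\{1/2,1\}$ and $\kappa$ large, \eqref{eq:conc} and \eqref{eq:ker} imply
\[
\cZ_{\kappa,t}\le2\int_{O_1}q_t(r,r)\,m(\dd r)\le C\,.
\]

To prove \eqref{eq:dom}, let $\mathsf Kf(r)=\bE_{r,1/2}[\Phi f(X_{1/2})]$. By the Cauchy--Schwarz inequality, the symmetry of $q_{1/2}$ and the bound $\Lambda_\kappa\ge-C$, the norm of $\mathsf K$ on $L^2(m)$ is at most $C\sup_{O_1}\E_r[\Phi^2]^{1/2}$. By \eqref{eq:one} and the semigroup property,
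\[
\cZ_{\kappa,1}\Q^\kappa[\Phi]=\int\big\langle q_{1/4}(r,\cdot),\mathsf Kq_{1/4}(r,\cdot)\big\rangle_{L^2(m)}\,m(\dd r)\le\|\mathsf K\|\,\cZ_{\kappa,1/2}\,.\qedhere
\]
\end{proof}

\section{Formulations of the SPDEs and an approximation result}\label{sec:forms}

\subsection{Formulation of the penalised equation}\label{sec:pen}
We recall some classical facts, see \cite{Fun83,AR}. The drift of \eqref{eq:SPDE} is locally Lipschitz and one-sided Lipschitz, so the equation has a unique global solution in $\cC$. The form
\[
\cE_\kappa(F,G)=\frac12\,\Q^\kappa\big[\langle\nabla F,\nabla G\rangle\big]\,,\qquad F,G\in\cF\,,
\]
is closable in $L^2(\Q^\kappa)$, and the diffusion associated with its closure solves \eqref{eq:SPDE}. We write $T^\kappa_t$ and $R^\kappa_\lambda$ for its semigroup and resolvent. Composing with Fourier projections shows that $C^1_b(\cH)\subset D(\cE_\kappa)$.

Fix $c\in\T$, $\ell\in(0,1/4]$ and a unit vector $e$. Let $(J^{\kappa,\pm},\sigma^{\kappa,\pm})$ be the functionals of Proposition~\ref{prop:joint}, evaluated on the loops $s\mapsto w_{c\pm s}$. Define $V^\kappa\in\cH$, vanishing outside $[c-\ell,c+\ell]$, and $\Sigma^\kappa\in\R$ by
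\[
V^\kappa_{c\pm s}=J^{\kappa,\pm}_s\quad(0\le s\le\ell)\,,\qquad\Sigma^\kappa=\sigma^{\kappa,+}+\sigma^{\kappa,-}-\dive_m\xi(w_c)\,,
\]
where $\dive_m\xi=\psi^{-2}\dive(\psi^2\xi)$. Since $D\pi\,\nabla S=0$, the vector $\nabla S(r)$ is normal to $M$ at $\pi(r)$, and so $\xi\cdot\nabla S=0$. Therefore
\[
\dive_m\xi=\dive\xi+2\xi\cdot\nabla\log\theta\,.
\]
This bounded continuous function does not depend on $\kappa$. On $M$ it equals the Riemannian divergence of $Pe$. We define $V$ and $\Sigma$ under $\Q$ in the same way, from $(J,\sigma)$. Note that $V$ is tangent and $|V|\le C$.

We call $G$ \emph{admissible} for $(c,\ell)$ if $G=g(w_c,w_{x_1},\dots,w_{x_j})$, with $g\in C_b^1$ and $|x_i-c|\ge\ell$ for all $i$. We write $\partial G$ for the derivative of $g$ in its first argument, in the direction $\xi(w_c)$.

\begin{lemma}\label{lem:ibp}
For every $F\in D(\cE_\kappa)$ and every admissible $G$,
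\begin{equation}\label{eq:ibpk}
\Q^\kappa\big[G\,\langle\nabla F,V^\kappa\rangle\big]=\Q^\kappa\big[F\,(G\,\Sigma^\kappa-\partial G)\big]\,.
\end{equation}
Let $\kappa\to+\infty$ along a sequence, and let $w^\kappa\sim\Q^\kappa$ and $w\sim\Q$ be coupled so that $w^\kappa\to w$ almost surely. Then $V^\kappa(w^\kappa)\to V(w)$ and $\Sigma^\kappa(w^\kappa)\to\Sigma(w)$ in mean square, in $\cH$ and $\R$ respectively.
\end{lemma}

\begin{proof}
Let $\Psi^\pm$ be as in Proposition~\ref{prop:diff}(3). As $\xi$ has compact support,
\[
\int m(\dd r)\,(\xi\cdot\nabla_r+\dive_m\xi)\big(\bE_{r,\ell}[\Psi^+]\,\bE_{r,\ell}[\Psi^-]\big)=0\,.
\]
Set $\Psi=\Psi^+(X^+)\Psi^-(X^-)$. By \eqref{eq:bismut}, the variable $\Xi=D\Psi\,V^\kappa-\Psi\,\Sigma^\kappa$ has integral zero under $\int m(\dd r)\,\bE_{r,\ell}\otimes\bE_{r,\ell}$. Since $J^{\kappa,\pm}_\ell=0$, this remains true after multiplying $\Xi$ by smooth compactly supported functions of $X_\ell^+$ and of $X_\ell^-$. By \eqref{eq:two}, it follows that $\Q^\kappa[\Xi\mid w_{c-\ell},w_{c+\ell}]=0$. By the Markov property, $\Xi$ is also centred given the whole loop outside $(c-\ell,c+\ell)$.

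If $F$ and $G$ are imaginary exponentials of linear functionals, then $FG$ is the product of such a $\Psi$ and of a bounded function of the loop outside this arc. This proves \eqref{eq:ibpk} in that case. The general case follows by linearity and density, since $V^\kappa$ and $\Sigma^\kappa$ are square integrable.

By invariance under rotation and reflection of $\T$, Proposition~\ref{prop:joint} applies on both sides of $c$. Let $\Gamma^\kappa$ be one of $J^{\kappa,\pm},\sigma^{\kappa,\pm}$, and let $\Gamma$ be its analogue under $\Q$. For every bounded continuous $\Gamma'$ on $\cC$,
\[
\Q^\kappa\big[\|\Gamma^\kappa-\Gamma'\|^2\big]\longrightarrow\Q\big[\|\Gamma-\Gamma'\|^2\big]\,.
\]
The limit can be made arbitrarily small by the choice of $\Gamma'$, and $\Gamma'(w^\kappa)\to\Gamma'(w)$ in mean square. The second assertion follows.
\end{proof}

\subsection{Formulation of the manifold-valued equation}\label{sec:limit}

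\begin{definition}\label{def:weak}
A field $\zeta\in L^2(\Q;\cH)$ with $\zeta_x\in T_{w_x}M$ is a \emph{weak gradient} of $F\in L^2(\Q)$ if, for all $(c,\ell,e)$ and all admissible $G$,
\begin{equation}\label{eq:ibp}
\Q\big[G\,\langle\zeta,V\rangle\big]=\Q\big[F\,(G\,\Sigma-\partial G)\big]\,.
\end{equation}
\end{definition}

Letting $\kappa\to+\infty$ in \eqref{eq:ibpk} shows that $\nabla^MF$ is a weak gradient of every $F\in\cF$.

\begin{lemma}\label{lem:uniq}
A function has at most one weak gradient.
\end{lemma}

\begin{proof}
Let $\zeta$ be a weak gradient of $0$, and let $G=g(w_{x_1},\dots,w_{x_j})$ with $g\in C_b^1$. If $c$ is not one of the $x_i$ and $\ell$ is small, then $\Q[G\langle\zeta,V\rangle]=0$. By \eqref{eq:Y} and \eqref{eq:v},
\[
\big\|V_x-\chi_{|x-c|}P(w_x)e\big\|_{L^2(\Q)}\le C\sqrt\ell\qquad\text{for }|x-c|\le\ell\,.
\]
Hence
\[
\Big|\frac1\ell\int_{c-\ell}^{c+\ell}\chi_{|x-c|}\,\Q[G\,\zeta_x\cdot e]\,\dd x\Big|\le\frac C{\sqrt\ell}\int_{c-\ell}^{c+\ell}\|\zeta_x\|_{L^2(\Q)}\,\dd x\,.
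\]
By Lebesgue's differentiation theorem, $\Q[G\,\zeta_c\cdot e]=0$ for almost every $c$. Letting $G$ and $e$ range over countable total families gives $\zeta=0$.
\end{proof}

Identity \eqref{eq:ibp} is stable under $L^2$ convergence of $(F,\zeta)$. By Lemma~\ref{lem:uniq}, the form \eqref{eq:E} is therefore well defined and closable, and $\nabla^MF$ is the weak gradient of every $F\in D(\cE)$. The chain rule shows that the closure is a Dirichlet form. We write $T_t$ and $R_\lambda$ for its semigroup and resolvent.

As before, $C_b^1(\cH)\subset D(\cE)$. In particular $D(\cE)$ contains the functions
\[
f\Big(\int_\T g_1(x,w_x)\,\dd x,\dots,\int_\T g_j(x,w_x)\,\dd x\Big)
\]
used as a core in \cite{RWZZ}, so the two definitions of the form agree.

\subsection{Approximation result}
The next statement allows us to recognise elements of $D(\cE)$.

\begin{proposition}\label{prop:HW}
If $F\in L^\infty(\Q)$ has a weak gradient $\zeta$, then $F\in D(\cE)$ and $\nabla^MF=\zeta$.
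\end{proposition}

\begin{proof}
We may assume that $|F|\le1$. Let $N\ge4$ be a power of $2$, let $\ell=1/N$ and let $a\in\T$. Denote by $\cG_N$ the $\sigma$-field generated by the values of $w$ at the points $x_i=a+i\ell$. These values have a smooth positive density on $M^N$, proportional to $\prod_iq^M_\ell(y_i,y_{i+1})$. Given $\cG_N$, the $N$ pieces of the loop are independent. Write
\[
\Q[F\mid\cG_N]=f_N(w_{x_1},\dots,w_{x_N})\,,\qquad D_N=\Q\big[\Var(F\mid\cG_N)\big]\,.
\]
By martingale convergence, $D_N\to0$. The constants below may depend on $\|\zeta\|_{L^2(\Q;\cH)}$, but not on $N$ or $a$.

\smallskip
\emph{Step 1: the gradient of $f_N$.} Let $V_{i,\alpha}$, $\Sigma_{i,\alpha}$ and $\partial_{i,\alpha}$ correspond to $c=x_i$ and to the $\alpha$-th basis vector of $\R^d$. Every smooth function $G$ of the grid values is admissible. Identity \eqref{eq:ibp} for the constant function $1$ shows that the adjoint of $\partial_{i,\alpha}$, with respect to the law of the grid values, is
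\[
G\mapsto G\,\Q[\Sigma_{i,\alpha}\mid\cG_N]-\partial_{i,\alpha}G\,.
\]
Identity \eqref{eq:ibp} for $F$ then states that, in the sense of distributions on $M^N$,
\begin{equation}\label{eq:der}
\partial_{i,\alpha}f_N=\Q\big[\langle\zeta,V_{i,\alpha}\rangle\mid\cG_N\big]-\Cov(F,\Sigma_{i,\alpha}\mid\cG_N)\,.
\end{equation}
Since $\sum_\alpha|\partial_{i,\alpha}f_N|^2=|\nabla_if_N|^2$, we have $f_N\in H^1(M^N)$. We set
\[
\mathsf e_N=N\sum_i\Q\big[|\nabla_if_N|^2\big]\,.
\]

The fields $V_{i,\alpha}$ are bounded and supported on arcs of length $2\ell$, which cover $\T$ twice. The first term of \eqref{eq:der} thus contributes at most $C\|\zeta\|^2_{L^2(\Q;\cH)}$ to $\mathsf e_N$.

For the second term, we write in \eqref{eq:Jlim}
\[
\frac1\ell\int_0^\ell v_s\cdot\dd Y_s=\frac1\ell\,v_0\cdot(Y_\ell-Y_0)+\frac1\ell\int_0^\ell(v_s-v_0)\cdot\dd Y_s\,.
\]
The first summand is a function of the grid values. The second is bounded in every $L^p$ uniformly in $\ell$, because $\|v_s-v_0\|_{L^p}\le C_p\sqrt s$. Consequently
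\[
A_N:=\max_{i,\alpha}\Var(\Sigma_{i,\alpha}\mid\cG_N)\qquad\text{satisfies}\qquad\Q[A_N^{10}]\le CN\,.
\]
The variable $\Sigma_{i,\alpha}$ depends only on the two pieces adjacent to $x_i$. For fixed $\alpha$, those with $i$ of a given parity are therefore conditionally independent. Bessel's inequality gives
\[
\sum_{i,\alpha}\Cov(F,\Sigma_{i,\alpha}\mid\cG_N)^2\le2d\,A_N\Var(F\mid\cG_N)\,.
\]
By H\"older's inequality and the bound $\Var(F\mid\cG_N)\le1$, we conclude that
\begin{equation}\label{eq:step1}
\mathsf e_N\le C+CN^{11/10}D_N^{9/10}\,.
\end{equation}

\smallskip
\emph{Step 2: refining the grid.} Given $\cG_N$, the midpoints of the $N$ pieces are independent. For a piece with endpoints $y,y'$, the law of the midpoint is
\[
\nu(\dd z)\propto q^M_{\ell/2}(y,z)\,q^M_{\ell/2}(z,y')\,\dd z\,.
\]
Let $\mathsf r$ be the geodesic distance on $M$. For $t\le1$, and for pairs of points at distance less than half the injectivity radius, one has uniformly
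\[
p_t(y,z)\asymp t^{-(d-k)/2}e^{-\mathsf r(y,z)^2/(2t)}\,,
\]
see \cite[Theorem 5.1.1]{Hsu}. Also $q^M_t\asymp p_t$, since $\Lambda$ is bounded on $M$.

Fix $\delta>0$ small and let $\mathsf B$ be the geodesic ball with centre $y$ and radius $\delta$. Suppose that $\mathsf r(y,y')\le\delta$. In normal coordinates at $y$, the set $\mathsf B$ is a Euclidean ball, $\mathsf r(y,z)^2=|z|^2$, and $z\mapsto\mathsf r(z,y')^2$ is convex on $\mathsf B$. Up to a factor bounded above and below, $\nu(\cdot\mid\mathsf B)$ thus has a density $e^{-\phi}$ with $\nabla^2\phi\ge2\ell^{-1}I$. Such a density on a convex set has Poincar\'e constant at most $\ell/2$, and a bounded factor changes this constant by a bounded amount \cite{BGL}. Hence, for all $y,y'$ and all $g\in H^1(M)$ with $|g|\le1$,
\[
\Var_\nu(g)\le C\ell\,\nu\big[|\nabla g|^2\big]+4\nu(M\setminus\mathsf B)+\mathbf 1_{\{\mathsf r(y,y')>\delta\}}\,.
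\]
The last two terms have expectation at most $C\ell^3$ under $\Q$, by the moment bounds on Brownian increments. The Efron--Stein inequality over the $N$ midpoints gives
\begin{equation}\label{eq:step2}
D_N-D_{2N}=\Q\big[\Var(f_{2N}\mid\cG_N)\big]\le CN^{-2}(1+\mathsf e_{2N})\,.
\end{equation}

\smallskip
\emph{Step 3: iteration.} Suppose that $\mathsf e_N\le CN^\gamma$ for all $N$, with $0\le\gamma<2$. Summing \eqref{eq:step2} over dyadic scales gives $D_N\le CN^{\gamma-2}$. Then \eqref{eq:step1} gives
\[
\mathsf e_N\le C\big(1+N^{0.9\gamma-0.7}\big)\,.
\]
Since $D_N\le1$, we can start from $\gamma=1.1$. One iteration gives $\gamma=0.29$, and a second gives $\gamma=0$. Thus
\begin{equation}\label{eq:step3}
\mathsf e_N\le C\,,\qquad D_N\le CN^{-2}\,.
\end{equation}

\smallskip
\emph{Step 4: averaging over the grid.} Point evaluations are not differentiable on $\cH$, but their averages are. For a function $f$ on $[0,\ell]\times M^N$, set
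\[
\mathcal If(w)=N\int_0^\ell f(a,w_{a+\ell},\dots,w_{a+N\ell})\,\dd a\,.
\]
If $f$ is smooth, we extend it to a smooth compactly supported function on $[0,\ell]\times\R^{dN}$. Then $\mathcal If\in C_b^1(\cH)$, and $\nabla^M\mathcal If$ equals $N\nabla_if(a,\cdot)$ at the point $a+i\ell$. Hence
\begin{equation}\label{eq:avg}
2\cE(\mathcal If,\mathcal If)=N\int_0^\ell N\sum_i\Q\big[|\nabla_if(a,\cdot)|^2\big]\,\dd a\,.
\end{equation}
By density, $\mathcal I$ maps $L^2((0,\ell);H^1(M^N))$ into $D(\cE)$, and \eqref{eq:avg} holds on this space.

We take $f(a,\cdot)=f_N$, the conditional expectation for the grid based at $a$. A jointly measurable version is obtained by conditioning on the product space $[0,\ell]\times\cC$. By \eqref{eq:step3}, \eqref{eq:avg} and Jensen's inequality, $F_N=\mathcal If$ satisfies
\[
\cE(F_N,F_N)\le C\,,\qquad\Q\big[(F_N-F)^2\big]\le CN^{-2}\,.
\]
A closed form is lower semicontinuous, so $F\in D(\cE)$. Lemma~\ref{lem:uniq} gives $\nabla^MF=\zeta$.
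\end{proof}

\section{Proof of Theorem~\ref{thm:dyn}}\label{sec:dyn}

\subsection{Tightness estimates}

\begin{proposition}\label{prop:tight}
The family $(u^\kappa)$ is tight in $C([0,\infty)\times\T,\R^d)$.
\end{proposition}

\begin{proof}
Fix $T>0$ and a smooth $\phi\in\cH$. Since $u^\kappa$ is stationary and reversible, the Lyons--Zheng decomposition \cite{LZ} gives, for $t\le T$,
\[
\langle u^\kappa_t-u^\kappa_0,\phi\rangle=\tfrac12\mathsf M_t-\tfrac12\big(\widehat{\mathsf M}_T-\widehat{\mathsf M}_{T-t}\big)\,.
\]
Here $\mathsf M$ and $\widehat{\mathsf M}$ are continuous martingales with bracket $t\|\phi\|^2$, for the forward and the time-reversed filtration respectively. Therefore
\[
\big\|\langle u^\kappa_t-u^\kappa_s,\phi\rangle\big\|_{L^p}\le C_p\|\phi\|\,|t-s|^{1/2}\,.
\]
Take for $\phi$ a mollifier of width $\eps$ centred at $x$, multiplied by a basis vector. By stationarity and Proposition~\ref{prop:mom},
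\[
\|u^\kappa_t(x)-u^\kappa_s(x)\|_{L^p}\le C_p\big(\eps^{1/2}+\eps^{-1/2}|t-s|^{1/2}\big)\,.
\]
For $|t-s|\le1$, the choice $\eps=|t-s|^{1/2}$ yields
\[
\|u^\kappa_t(x)-u^\kappa_s(x')\|_{L^p}\le C_p\big(|t-s|^{1/4}+|x-x'|^{1/2}\big)\,.
\]
As $u^\kappa_0(0)$ is tight, Kolmogorov's criterion applies.
\end{proof}

\subsection{Identification of the limit}
We let $\kappa\to+\infty$ along an arbitrary sequence. By Theorem~\ref{thm:static} and Skorokhod's theorem, we can couple $w^\kappa\sim\Q^\kappa$ and $w\sim\Q$ so that $w^\kappa\to w$ almost surely.

\begin{proposition}\label{prop:res}
For all $f,g\in C_b(\cC)$ and $\lambda>0$, we have $\Q^\kappa[g\,R^\kappa_\lambda f]\to\Q[g\,R_\lambda f]$.
\end{proposition}

\begin{proof}
Set $F_\kappa=\lambda R^\kappa_\lambda f$. Then $|F_\kappa|\le\|f\|_\infty$, and
\begin{equation}\label{eq:res}
\lambda\,\Q^\kappa[F_\kappa G]+\tfrac12\,\Q^\kappa\big[\langle\nabla F_\kappa,\nabla G\rangle\big]=\lambda\,\Q^\kappa[fG]\,,\qquad G\in D(\cE_\kappa)\,.
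\end{equation}
Taking $G=F_\kappa$ shows that $\nabla F_\kappa$ is bounded in $L^2(\Q^\kappa;\cH)$. Along a subsequence, $F_\kappa(w^\kappa)$ and $\nabla F_\kappa(w^\kappa)$ thus converge weakly in $L^2$ of the underlying probability space, to some $\tilde F$ and $\tilde\zeta$. Set
\[
F(w)=\E[\tilde F\mid w]\,,\qquad\zeta(w)=P(w)\,\E[\tilde\zeta\mid w]\,.
\]
The function $F$ is bounded.

Consider \eqref{eq:ibpk} with $F_\kappa$ in place of $F$. By Lemma~\ref{lem:ibp}, the factors that multiply $F_\kappa$ and $\nabla F_\kappa$ converge strongly, and their limits are functions of $w$. Since $V$ is tangent, we obtain \eqref{eq:ibp} in the limit. So $\zeta$ is a weak gradient of $F$. By Proposition~\ref{prop:HW}, $F\in D(\cE)$ and $\nabla^MF=\zeta$.

Let $\tilde\pi\in C_c^\infty(\R^d,\R^d)$ coincide with $\pi$ near $M$. For $G\in\cF$, the function $\tilde G(w)=G(\tilde\pi\circ w)$ belongs to $C_b^1(\cH)$. On loops in $M$ we have $\tilde G=G$ and $\nabla\tilde G=\nabla^MG$. Passing to the limit in \eqref{eq:res} with the test function $\tilde G$ gives
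\[
\lambda\,\Q[FG]+\cE(F,G)=\lambda\,\Q[fG]\,,\qquad G\in\cF\,.
\]
As $\cF$ is dense in $D(\cE)$, this means that $F=\lambda R_\lambda f$. Hence $\Q^\kappa[gF_\kappa]\to\lambda\Q[g\,R_\lambda f]$. The limit does not depend on the subsequence, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Let $f\in C_b(\cC)$. The functions $t\mapsto\Q^\kappa[f\,T^\kappa_tf]$ are uniformly bounded and nonincreasing. By Proposition~\ref{prop:res}, their Laplace transforms converge to that of the continuous function $t\mapsto\Q[f\,T_tf]$. They therefore converge at every $t>0$. By polarisation, $\Q^\kappa[g\,T_t^\kappa f]\to\Q[g\,T_tf]$ for all $f,g\in C_b(\cC)$. Hence
\[
\Q^\kappa\big[(T^\kappa_tf-g)^2\big]=\Q^\kappa[f\,T^\kappa_{2t}f]-2\Q^\kappa[g\,T^\kappa_tf]+\Q^\kappa[g^2]\longrightarrow\Q\big[(T_tf-g)^2\big]\,.
\]
Write $f_\kappa\rightsquigarrow f$ if $f_\kappa(w^\kappa)\to f(w)$ in mean square. Choosing $g$ close to $T_tf$ in $L^2(\Q)$ shows that $T^\kappa_tf\rightsquigarrow T_tf$ for $f\in C_b(\cC)$. The semigroups are contractions and $C_b(\cC)$ is dense in $L^2(\Q)$. Thus $f_\kappa\rightsquigarrow f$ implies $T^\kappa_tf_\kappa\rightsquigarrow T_tf$, for any $f\in L^2(\Q)$. This convergence is also preserved under multiplication by an element of $C_b(\cC)$.

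By induction and the Markov property, for $t_0<\dots<t_j$ and $f_0,\dots,f_j\in C_b(\cC)$,
\[
\E\big[f_0(u^\kappa_{t_0})\cdots f_j(u^\kappa_{t_j})\big]\longrightarrow\Q\big[f_0\,T_{t_1-t_0}\big(f_1\cdots T_{t_j-t_{j-1}}f_j\big)\big]\,.
\]
These are the finite-dimensional distributions of the stationary process associated with $\cE$. Together with Proposition~\ref{prop:tight}, this proves the theorem.
\end{proof}

\end{document}
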